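\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\OO{{\mathcal O}}
\def\J{{\mathcal J}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\cU{{\mathcal U}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\bX{{\overline X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The Severi inequality for birational Albanese maps]{The sharp Severi inequality for surfaces with birational Albanese map}
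\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimal complex surface of general type whose Albanese map is birational onto its image satisfies $K^2\ge 6\chi+q-3$, with no restriction on the singularities of the image. The proof counts jets along the diagonal, and removes the curves contracted by the Albanese map by a local deformation. The slope $6$, which improves the slope $5$ of Barja, Pardini and Stoppino, is optimal: we show that $K^2=6\chi$ exactly when the canonical model is an ample divisor in an abelian threefold.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smooth minimal complex projective surface of general type, with Albanese map $a:S\to A$. We write $K=K_S$, $\chi=\chi(\OO_S)$ and $q=\dim A$. Our aim is to find the least value of $K^2/\chi$ when $a$ is birational onto its image, that is, when $S$ is birational to a subvariety of an abelian variety.

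When $a$ is generically finite one has the Severi inequality $K^2\ge 4\chi$, proved by Manetti for ample $K$ (\cite{Ma}) and by Pardini in general (\cite{P}). The surfaces with $K^2=4\chi$ are double covers of abelian surfaces (\cite{BPS1}, \cite{LZ}). For birational $a$, Barja, Pardini and Stoppino obtained
\[
K^2\ge 5\chi
\]
(\cite{BPS2}; see also \cite{J} for related inequalities). To our knowledge this is the best slope in the literature, and the optimal one has remained open. The natural candidate is $6$. Smooth ample divisors in abelian threefolds have $K^2=6\chi$. Moreover, if $a$ is an immersion then $\Omega_S^1$ is globally generated, so its Segre number $K^2-c_2=2(K^2-6\chi)$ is nonnegative. This argument breaks down when $a$ ramifies along curves or contracts them, and the two phenomena are dealt with in Theorems \ref{global} and \ref{local} respectively.

From now on $a$ is birational onto its image $X$. We factor it as
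\[
S\buildrel\pi\over\longrightarrow \bX\buildrel\nu\over\longrightarrow X\subset A,
\]
where $\nu$ is the normalization. We fix a very ample divisor $H$ on $S$ such that $R^1\pi_*\OO_S(lH)=0$ for all $l\ge1$. For a variety $Z$, let $\J^m_Z$ be the sheaf of jets of order $<m$. It is the quotient of $\OO_{Z\times Z}$ by the $m$-th power of the ideal of the diagonal, seen as an $\OO_Z$-module through the first projection. Pull-back of jets gives a map
\begin{equation}\label{u}
u_{m,l}:\ \F_{m,l}:=\J^m_\bX\otimes\pi_*\OO_S(lH)\longrightarrow \pi_*\bigl(\J^m_S(lH)\bigr),
\end{equation}
which is an isomorphism outside a finite set. The number $K^2-6\chi$ appears in the coefficient of $m^4$ in $\chi(\J^m_S)$, so terms of order $m^3$ will be negligible. The first result, in which birationality is essential, says that $h^1(\F_{m,l})$ is such a term.

\begin{theoremalpha}\label{global}
We have $h^1(\bX,\F_{m,l})=O(m^3)$, uniformly in $l\ge 0$.
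\end{theoremalpha}

The contracted curves change the Euler characteristic by two local terms of opposite signs, each of which can have order $m^4$. The second result says that the positive one prevails.

\begin{theoremalpha}\label{local}
Uniformly in $0\le l\le m$,
\[
\length R^1\pi_*\bigl(\J^m_S(lH)\bigr)\le \length(\coker u_{m,l})+O(m^3).
\]
\end{theoremalpha}

The reason is that a neighbourhood of the exceptional set of a \emph{minimal} resolution can be deformed to a surface without complete curves. This is known from work of Laufer (\cite{La}) and of Bogomolov and de Oliveira (\cite{BO}); we prove the formal version that we need.

These two estimates lead to the main result.

\begin{theoremalpha}\label{main}
Let $S$ be a minimal complex surface of general type whose Albanese map is birational onto its image. Then $q\ge3$ and
\[
K^2\ge 6\chi+q-3.
\]
Furthermore, $K^2=6\chi$ if and only if the canonical model of $S$ is an ample divisor in an abelian threefold.
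\end{theoremalpha}

The inequality uses only the case $l=0$ of Theorems \ref{global} and \ref{local}. The twist by $H$ is needed for the case of equality.

One special case shows what the contracted curves involve. Suppose that $X$ is a normal divisor in an abelian threefold. Then $K^2-6\chi=\sum_p(6p_g(p)+K_p^2)$, where $p$ runs over the singular points, $p_g(p)$ is the geometric genus and $K_p$ is the canonical cycle of the minimal resolution. Here Theorem \ref{main} amounts to Enokizono's Durfee-type inequality for hypersurface singularities (\cite{E}), which we do not use.

In dimension $n$ the corresponding question is whether $\mathrm{vol}(K)\ge (n+1)!\,\chi(\omega)$. We do not answer it for $n\ge3$, where exceptional divisors in general cannot be deformed away.

\section{Preliminaries on jets and on the difference map}\label{prelim}

The sheaf $\J^m_S$ is locally free and has a filtration with quotients $\Sym^j\Omega^1_S$, for $0\le j<m$. So it has rank $\binom{m+1}{2}$ and first Chern class $\binom{m+1}{3}K$. We have $\chi(\Sym^j\Omega^1_S)=(K^2-c_2)j^3/6+O(j^2)$. Hence Riemann--Roch and Noether's formula give, uniformly in $0\le l\le m$,
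\begin{equation}\label{RR}
\chi\bigl(\J^m_S(lH)\bigr)=\frac{K^2-6\chi}{12}\,m^4+\frac{K\cdot H}{6}\,lm^3+\frac{H^2}{4}\,l^2m^2+O(m^3).
\end{equation}

We will work with the normal fourfold $Y=S\times\bX$ and the difference map
\[
\delta:Y\longrightarrow A,\qquad (x,y)\mapsto \nu(y)-a(x).
\]
Let $L$ be the pull-back of $\OO_S(H)$ to $Y$. It is $\delta$-ample, because $(\mathrm{pr}_1,\delta):Y\to S\times A$ is finite. Let $\Delta\subset Y$ be the graph of $\pi$ and $\I$ its ideal. Note that $\delta(\Delta)=\{0\}$. We denote by $\ord_\Delta$ the order of vanishing at the generic point of $\Delta$, and set
\[
M_l=(\delta_*L^l)_0,\qquad M_l^{\ge m}=\{s\in M_l\ |\ \ord_\Delta s\ge m\}.
\]
An element of $M_l$ is a section of $\mathrm{pr}_1^*\pi_*\OO_S(lH)$ on a neighbourhood of the diagonal of $\bX\times\bX$. So it defines a global section of $\F_{m,l}$. Since $\J^m_S$ is torsion free, we obtain an injection
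\begin{equation}\label{sections}
M_l/M_l^{\ge m}\hookrightarrow H^0(\bX,\mathrm{im}\,u_{m,l}).
\end{equation}

Since $S$ is of general type, the stabilizer of $X$ in $A$ is finite. Hence $q\ge 3$, and $X$ is an ample divisor if $q=3$. It also follows that the Gauss map of $X$ is generically finite (\cite[(4.14)]{GH}). The space $V=H^0(A,\Omega^1_A)=H^0(S,\Omega^1_S)$ defines a rational map
\[
\varphi:\PP(\Omega^1_S)\dashrightarrow \PP^{q-1},
\]
which sends a tangent direction of $S$ to its image in the Lie algebra of $A$. The closure $T$ of the image of $\varphi$ spans $\PP^{q-1}$ and is swept out by a two-dimensional family of lines. A surface with this many lines is a plane. Therefore $T=\PP^2$ if $q=3$, and $\dim T=3$ if $q\ge4$. In the second case we set
\[
\tau=\deg\varphi\cdot\deg T .
\]

\begin{lemma}\label{clifford}
If $q\ge 4$ then $\tau\ge 2(q-3)$.
\end{lemma}

\begin{proof}
Let $S'\to S$ be a smooth model on which the Gauss map is a morphism. Let $N$ be the corresponding rank two quotient of $V\otimes\OO_{S'}$. On $p:\PP(N)\to S'$ we have the tautological sequence
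\[
0\to M\to p^*N\to\OO(1)\to0 .
\]
Two general forms $\omega_1,\omega_2\in V$ cut out a smooth irreducible curve $\Gamma\subset\PP(N)$, and $\deg\OO_\Gamma(1)=\tau$. The image of $\Gamma$ is a general curve section of $T$, so $h^0(\OO_\Gamma(1))\ge q-2$.

By adjunction $\omega_\Gamma=p^*(\omega_{S'}\otimes\det N)_{|\Gamma}$, hence $\omega_\Gamma(-1)=(p^*\omega_{S'}\otimes M)_{|\Gamma}$. The first factor has a nonzero section, because $p_g(S)>0$ and $\Gamma$ passes through a general point. The second has the nonzero section $\omega_1$. Indeed $\omega_1$ has finitely many zeros as a section of $N$, while $p(\Gamma)$ is the curve $\omega_1\wedge\omega_2=0$. So $\OO_\Gamma(1)$ is special, and Clifford's theorem gives $q-2\le \tau/2+1$.
\end{proof}

\section{Proof of Theorem \ref{global}}

The following lemma is extracted from Grothendieck's proof of the theorem on formal functions (\cite[\S\S3.3, 4.1]{EGA}).

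\begin{lemma}\label{rees}
Let $(B,\mathfrak n)$ be a noetherian local ring of dimension at most $4$, and $\fa\subset\mathfrak n$ an ideal. Let $W$ be a projective $B$-scheme with an ample line bundle $L$, and fix $i\ge1$. Assume that all the modules
\[
K_{m,l}=\ker\bigl(H^i(W,\fa^mL^l)\to H^i(W,L^l)\bigr)
\]
have finite length. Then $\length K_{m,l}=O(m^3)$, uniformly in $l\ge0$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\bigoplus_m\fa^m$. The sheaf $\bigoplus_m\fa^m\OO_W$ is the direct image of a coherent sheaf on $W\times_B\Spec\mathcal R$. By Serre's theorems, the $\mathcal R$-module $\bigoplus_mH^i(W,\fa^mL^l)$ is finitely generated, and it is zero for $l\gg0$. For each of the finitely many remaining $l$, the submodule $\bigoplus_mK_{m,l}$ is finitely generated, hence killed by a power of $\mathfrak n$. Since $\dim\mathcal R/\mathfrak n\mathcal R\le\dim \mathrm{gr}_\fa B\le4$, its Hilbert function is $O(m^3)$.
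\end{proof}

All estimates in the rest of this section are uniform in $l\ge 0$. Let $\fm$ be the ideal of $0\in A$ and $\fb=\fm\OO_Y\subset\I$. We first show that
\begin{equation}\label{fibre}
h^1(Y,L^l/\fb^mL^l)=O(m^3).
\end{equation}
Consider the exact sequence
\[
(R^1\delta_*L^l)_0\to H^1(Y,L^l/\fb^mL^l)\to (R^2\delta_*\fb^mL^l)_0\to (R^2\delta_*L^l)_0 .
\]
The image of the first map is a quotient of $R^1\delta_*L^l\otimes\OO_A/\fm^m$. The sheaf $R^1\delta_*L^l$ vanishes for $l\gg0$. For every $l$ it is supported on the locus where $\delta$ has positive-dimensional fibres, and this locus has dimension at most $3$. So the image of the first map has length $O(m^3)$. The kernel of the last map has length $O(m^3)$ by Lemma \ref{rees}, applied with $B=\OO_{\delta(Y),0}$ and $i=2$. This proves (\ref{fibre}).

Now we use birationality. The scheme $\delta^{-1}(0)=S\times_A\bX$ is finite over $S$, and it coincides with $\Delta$ over the normal locus of $X$. Therefore $\I^m/\fb^m$ is supported in dimension at most one, and $H^2(\I^mL^l/\fb^mL^l)=0$. From (\ref{fibre}) we get
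\begin{equation}\label{graph}
h^1(Y,L^l/\I^mL^l)=O(m^3).
\end{equation}

It remains to descend to $\bX$. Put $f=\pi\times\mathrm{id}:Y\to\bX\times\bX$. The ideal $\I$ is generated by the ideal of the diagonal of $\bX$, and $f_*L^l=\mathrm{pr}_1^*\pi_*\OO_S(lH)$. Hence there is a natural map
\[
\F_{m,l}\longrightarrow f_*(L^l/\I^mL^l),
\]
which is an isomorphism outside a fixed finite set. Its cokernel is the kernel of $R^1f_*(\I^mL^l)\to R^1f_*L^l$. This has length $O(m^3)$ by Lemma \ref{rees}, applied with $i=1$ to the local rings of $\bX\times\bX$. By the Leray spectral sequence,
\[
h^1(\F_{m,l})\le h^1\bigl(f_*(L^l/\I^mL^l)\bigr)+O(m^3)\le h^1(Y,L^l/\I^mL^l)+O(m^3),
\]
and we conclude by (\ref{graph}). \qed

\section{Deformations of a minimal resolution}\label{deformations}

Theorem \ref{local} is local at the points $p\in\bX$ over which $\pi$ is not an isomorphism. Fix such a point, and an affine neighbourhood $\Spec R$ which contains no other. Put $U=\pi^{-1}(\Spec R)$ and $E=\pi^{-1}(p)$. Every coherent sheaf on $U$ has finite-dimensional $H^1$ and vanishing $H^2$.

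\smallskip
\noindent\textbf{A deformation in which no exceptional divisor survives. }
Let $Z\neq0$ be an effective divisor supported on $E$, with local equation $z$. The map $T_U\to\OO_U(Z)/\OO_U=\OO_Z(Z)$ given by $v\mapsto v(z)/z$ induces
\[
o_Z:H^1(U,T_U)\longrightarrow H^1(\OO_Z(Z)).
\]
If $Z$ lifts, as a Cartier divisor, to the first order deformation of $U$ with class $v$, then $o_Z(v)=0$.

\begin{lemma}\label{obstruction}
The map $o_Z$ is nonzero.
\end{lemma}

\begin{proof}
Write $Z=\sum n_jE_j$, with all $n_j>0$. Then $o_Z=\sum n_j\,\iota_j\circ o_{E_j}$, where $\iota_j:H^1(\OO_{E_j}(E_j))\to H^1(\OO_Z(Z))$ is induced by $\OO_U(E_j)\subset\OO_U(Z)$. The map $T_U\to\bigoplus_j\OO_{E_j}(E_j)$ is onto outside a finite set, so it is onto on $H^1$. Since $K$ is nef,
\[
\chi(\OO_{E_j}(E_j))=\tfrac12(E_j^2-K\cdot E_j)<0,
\]
so every $H^1(\OO_{E_j}(E_j))$ is nonzero. It is therefore enough to find one index $i$ such that $\iota_i$ is injective.

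By negative definiteness there is a $\mathbb Q$-divisor $G=\sum a_jE_j$ with $a_j>0$ and $G\cdot E_j<0$ for all $j$. Rescale it so that its largest coefficient, say $a_i$, equals $1$. We claim that every effective divisor $D\ne0$ supported on $Z$ has a component $C$ with $(D+E_i)\cdot C<0$. By the choice of $i$ we can write
\[
D+E_i-G=P-N,
\]
where $P\ge0$ is supported on $D$, and $N\ge0$ has no component in common with $D$. If the claim failed, we would have $P\cdot C>0$ for every component $C$ of $D$. Then $P\neq0$ and $P^2>0$, which is absurd.

For such a component $C$ we have $H^0(\OO_C(D+E_i))=0$. By induction on $D$ it follows that $H^0\bigl(\OO_U(D+E_i)/\OO_U(E_i)\bigr)=0$. Taking $D=Z-E_i$, we see that $\iota_i$ is injective.
\end{proof}

There are countably many divisors $Z$, so we can choose $v\in H^1(U,T_U)$ with $o_Z(v)\ne0$ for all of them. Since $H^2(T_U)=H^2(\OO_U)=0$, there is a compatible system of deformations $U_n$ of $U$ over $\C[t]/(t^{n+1})$ such that $U_1$ has class $v$, and $\OO_U(H)$ lifts to a compatible system of line bundles $H_n$. Put
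\[
\widetilde R=\varprojlim H^0(\OO_{U_n}),
\]
and let $R'\subset R$ be the image of $\widetilde R$.

\begin{proposition}\label{family}
The subalgebra $R'$ has finite codimension in $R$, and $\widetilde R$ is noetherian and $t$-adically complete. There is a projective morphism $\rho:\cU\to\Spec\widetilde R$ whose reductions modulo $t^{n+1}$ are the $U_n$. The scheme $\cU$ is flat over $\C[[t]]$, and $\rho$ has finite fibres except over the point $\rho(E)$.
\end{proposition}

\begin{proof}
The numbers $h_n=h^1(\OO_{U_n})$ are finite. They are nondecreasing, because $H^2(\OO_U)=0$. For $k>n$, consider the sequence
\[
0\to\OO_{U_{k-n-1}}\buildrel{t^{n+1}}\over\longrightarrow\OO_{U_k}\to\OO_{U_n}\to0 .
\]
It shows that the cokernel of $H^0(\OO_{U_k})\to H^0(\OO_{U_n})$ has dimension $h_{k-n-1}-h_k+h_n\le h_n$. So the images stabilize as $k\to\infty$, and $\dim R/R'\le h_0$. The same sequence shows that the kernel of $\widetilde R\to H^0(\OO_{U_n})$ is $t^{n+1}\widetilde R$. Hence $\widetilde R$ is $t$-adically complete and $\widetilde R/t\widetilde R=R'$. As $R$ is finite over $R'$, the algebra $R'$ is finitely generated by the Artin--Tate lemma. Thus $\widetilde R$ is noetherian.

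The morphism $U\to\Spec R'$ is proper and the ample bundle $\OO_U(H)$ lifts. So Grothendieck's algebraization theorem (\cite[5.4.5]{EGA}) provides $\rho$. All closed points of $\cU$ lie on $U$, since $t$ is in the Jacobson radical of $\widetilde R$. At each of them $t$ is a nonzerodivisor and the local ring is regular of dimension $3$. In particular $\cU$ is regular, and flat over $\C[[t]]$.

Let $\mathcal E\subset\cU$ be the closed set of points which are not isolated in their fibre. Then $\mathcal E\cap U=E$ as sets. Suppose that a fibre outside $\{t=0\}$ has a positive-dimensional component. Let $\eta$ be its generic point, $x$ one of its closed points, and $y$ a closed point of $\cU$ in the closure of $x$. Then $\eta,x,y$ form a chain of strict specializations. The closure $\mathcal Z$ of $\eta$ lies in $\mathcal E$, so it meets $U$ only inside $E$. Since $\dim\OO_{\cU,y}=3$, it follows that $\mathcal Z$ has codimension one, hence is a Cartier divisor. Then $Z=\mathcal Z\cap U$ is a nonzero divisor supported on $E$ which lifts to $U_1$. This contradicts the choice of $v$.
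\end{proof}

\noindent\textbf{Proof of Theorem \ref{local}. }
Write $J=\J^m_U(lH)$. The sheaves of relative jets of order $<m$ of the $U_n$, twisted by $H_n^l$, form a compatible system of vector bundles. By Grothendieck's existence theorem (\cite[5.1.4]{EGA}) they come from a vector bundle $\widetilde J$ on $\cU$, whose sections are the compatible systems of sections. By Proposition \ref{family}, $H^2(\cU,\widetilde J)=0$, and $H^1(\cU,\widetilde J)$ is a finite $\widetilde R$-module supported at $\rho(E)$. So the latter has finite dimension. From the exact sequence
\[
H^0(\widetilde J)\to H^0(J)\to H^1(\widetilde J)\buildrel t\over\longrightarrow H^1(\widetilde J)\to H^1(J)\to0
\]
we get
\begin{equation}\label{bockstein}
h^1(U,J)=\dim\coker\bigl(H^0(\widetilde J)\to H^0(J)\bigr).
\end{equation}

Let $N_l=H^0(U,\OO_U(lH))$, and let $I\subset R\otimes_\C R$ be the ideal of the diagonal. Over $\Spec R$ the map $u_{m,l}$ is
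\[
(N_l\otimes_\C R)/I^m(N_l\otimes_\C R)\longrightarrow H^0(J).
\]
By (\ref{bockstein}), it suffices to find a subspace of codimension $O(m^3)$ in its source whose image lifts to $H^0(\widetilde J)$.

Let $\fc=\{r\in R\ |\ rR\subset R'\}$. It is an ideal of finite codimension in $R$. Every element of $\fc N_l$ lifts to a compatible system of sections of the $H_n^l$. For $l=0$ this holds because $\fc\subset R'$, and for $l\ge1$ because $H^1(U,\OO_U(lH))=0$. Hence the image of
\[
\fc N_l\otimes\fc=(\fc\otimes\fc)(N_l\otimes R)
\]
lifts to $H^0(\widetilde J)$.

The ideal $\fc\otimes\fc$ defines a scheme of dimension at most $2$ which meets the diagonal in a finite set. So the ring $(R\otimes R)/(\fc\otimes\fc+I^m)$ has length $O(m^2)$. At each of the finitely many points involved, $N_l$ is generated by $O(l+1)$ elements, because the fibres of $\pi$ have dimension at most one. The codimension in question is therefore $O(m^2(l+1))$, which is $O(m^3)$ for $l\le m$. \qed

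\section{Proof of Theorem \ref{main}}\label{proof}

Let $\G$ be the image of $u_{m,l}$. By the Leray spectral sequence and Theorem \ref{local},
\begin{align*}
\chi\bigl(\J^m_S(lH)\bigr)&=\chi(\G)+\length(\coker u_{m,l})-\length R^1\pi_*\bigl(\J^m_S(lH)\bigr)\\
&\ge\chi(\G)-O(m^3).
\end{align*}
The kernel of $u_{m,l}$ has finite length, so $h^1(\G)=h^1(\F_{m,l})=O(m^3)$ by Theorem \ref{global}. Together with (\ref{sections}) this gives, uniformly in $0\le l\le m$,
\begin{equation}\label{key}
\chi\bigl(\J^m_S(lH)\bigr)\ge\dim M_l/M_l^{\ge m}-O(m^3).
\end{equation}

\smallskip
\noindent\textbf{The inequality. }
Take $l=0$. Then (\ref{RR}) and (\ref{key}) show at once that $K^2\ge6\chi$, which is the assertion for $q=3$. Assume $q\ge4$.

Let $\mathrm{gr}\,M_0$ be the graded ring of $M_0$ with respect to $\ord_\Delta$. The leading forms of the pull-backs of local coordinates at $0\in A$ span $V$. So they generate the homogeneous coordinate ring $B_T$ of $T$ inside $\mathrm{gr}\,M_0$. Since $\dim T=3$, the length of $\OO_{\delta(Y),0}/\fm^m$ grows like $m^4$. Hence $\delta$ is generically finite onto its image, and the fraction field of $M_0$ is $\C(Y)$.

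The residue field of $\ord_\Delta$ is the function field of $\PP(\Omega^1_S)$, which has degree $e=\deg\varphi$ over $\C(T)$. Lift a basis to $\C(Y)$ and clear denominators. This gives $e$ elements of $M_0$, all of the same order $j_0$, whose leading forms are linearly independent over $B_T$. Therefore
\[
\dim M_0/M_0^{\ge m}\ \ge\ e\sum_{j<m-j_0}\dim (B_T)_j\ =\ \frac{\tau}{24}\,m^4+O(m^3).
\]
By (\ref{RR}), (\ref{key}) and Lemma \ref{clifford} we obtain $K^2-6\chi\ge\tau/2\ge q-3$.

\smallskip
\noindent\textbf{The case of equality. }
An ample divisor $X$ with at most rational double points in an abelian threefold has $K_X^2=X^3$ and $\chi(\OO_X)=X^3/6$. This gives one implication.

Conversely, assume that $K^2=6\chi$. Then $q=3$ by the inequality, and $X$ is an ample divisor in $A$. So $\delta$ is surjective. Its general fibre is a curve, on which $L$ has degree
\[
d=H\cdot a^*X .
\]
We will prove that $d\le H\cdot K$.

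\smallskip
\emph{Step 1: $\delta$ has connected fibres.} This is a connectedness statement of Fulton--Hansen type (cf.\ \cite{D}), and we give a direct proof. Let $\bX\times\bX\to W\to A$ be the Stein factorization of the difference map. Since $\pi_1(S)\to\pi_1(A)$ is onto, it suffices to show that $W\to A$ is \'etale.

If it is not, then by purity it ramifies along a prime divisor of $W$. This divisor is dominated by a prime divisor $\mathcal D\subset\bX\times\bX$. As $X$ is ample, $X-C=A$ for every curve $C\subset A$. Hence $\mathcal D$ dominates both factors. At a general point $(x,y)$ of $\mathcal D$ the differential of the difference map is not surjective. So the tangent planes to $X$ at $\nu(x)$ and $\nu(y)$ coincide. Thus $\bX$ is covered by curves on which the Gauss map is constant, a contradiction.

\smallskip
\emph{Step 2: there is an integer $C>0$ such that, for $l\gg0$ and $m>Cl$,}
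\begin{equation}\label{count}
\dim M_l/M_l^{\ge m}\ge\bigl(dl+O(1)\bigr)\binom{m-Cl+2}{3}.
\end{equation}
The argument is an estimate of Izumi type (cf.\ \cite{I}). Let $\Lambda\subset\C(A)$ be the valuation ring of the order of vanishing $\ord_0$ at the origin, and let $t$ be a uniformizer. Since $T=\PP^2$, the valuation $\ord_\Delta$ restricts to $\ord_0$ on $\C(A)$.

Let $\Sigma$ be the closure of the generic fibre in $Y\times_A\Spec\Lambda$. For $l\gg0$, the free $\Lambda$-module $H^0(\Sigma,L^l)$ has rank $r=dl+O(1)$. It is generated by $M_l$, because $L$ is $\delta$-ample. Choose $s_1,\dots,s_r\in M_l$ which form a basis of it. We claim that, for a constant $C$ independent of $l$,
\begin{equation}\label{izumi}
\ord_\Delta s\le Cl\qquad\hbox{for all } s\in H^0(\Sigma,L^l)\smallsetminus tH^0(\Sigma,L^l).
\end{equation}

To see this, take a resolution of $Y$ which maps to the blow-up of $A$ at $0$, and on which $\ord_\Delta$ is the order along a prime divisor. Localizing at $\Lambda$ we get a regular model $\Sigma'\to\Sigma$. Its special fibre $\sum b_iF_i$ is connected by Step 1. One component, say $F_0$, corresponds to $\ord_\Delta$, and $b_0=1$. Since $Y$ is normal, $\Sigma'$ and $\Sigma$ have the same generic fibre. So a fixed power $t^c$ multiplies $H^0(\Sigma',L^l)$ into $H^0(\Sigma,L^l)$ for all $l$.

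Let $s$ be as in (\ref{izumi}), and put $x_i=\ord_{F_i}(s)/b_i$. As $s$ is not divisible by $t^{c+1}$ on $\Sigma'$, we have $\min_i x_i<c+1$. The horizontal part of the divisor of $s$ meets each $F_j$ nonnegatively, so
\[
\sum_{i\ne j}(x_i-x_j)\,b_i\,F_i\cdot F_j\le l\,L\cdot F_j .
\]
Given a real number $x$, multiply by $b_j$ and sum over the $j$ with $x_j\le x$. The terms with $x_i\le x$ cancel in pairs, and $L$ is nef on the special fibre. Hence
\[
\sum_{x_j\le x<x_i}(x_i-x_j)\,b_ib_j\,F_i\cdot F_j\le ld .
\]
By connectedness, two consecutive values among the $x_i$ differ by at most $ld$. This bounds $x_0=\ord_\Delta s$ linearly in $l$, and proves (\ref{izumi}).

It follows that, for $f_1,\dots,f_r\in\OO_{A,0}$,
\[
\ord_\Delta\Bigl(\sum f_is_i\Bigr)\le\min_i\ord_0f_i+Cl .
\]
So the kernel of the map $\OO_{A,0}^{\oplus r}\to M_l/M_l^{\ge m}$ defined by the $s_i$ is contained in $\fm^{m-Cl}\OO_{A,0}^{\oplus r}$. This gives (\ref{count}).

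\smallskip
\emph{Step 3: conclusion.} Fix $0<\varepsilon<1/C$, take $l=\lfloor\varepsilon m\rfloor$, and let $m\to\infty$. Since $K^2=6\chi$, the terms of order $m^4$ in (\ref{RR}), (\ref{key}) and (\ref{count}) give
\[
\frac{\varepsilon}{6}\,K\cdot H+\frac{\varepsilon^2}{4}\,H^2\ \ge\ \frac{\varepsilon}{6}\,d\,(1-C\varepsilon)^3 .
\]
Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we get $H\cdot K\ge d=H\cdot a^*X$.

On the other hand $\omega_X=\OO_X(X)$, so $K\sim a^*X-D$, where $D$ is the divisor of poles on $S$ of a local generator of $\omega_X$. The divisor $\pi_*D$ is the conductor divisor of $\nu$, hence effective. Moreover $-D$ is $\pi$-nef, because $K$ is nef. By the negativity lemma $D$ is effective. As $H$ is ample and $H\cdot D\le0$, we have $D=0$.

Thus $X$ is regular in codimension one. Being a hypersurface, it is normal. Its resolution $S\to X$ is crepant, so $X$ has at most rational double points. Since $\omega_X$ is ample, $X$ is the canonical model of $S$. \qed

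\begin{thebibliography}{BPS2}

\bibitem[BPS1]{BPS1} M. A. Barja, R. Pardini and L. Stoppino, \emph{Surfaces on the Severi line}, J. Math. Pures Appl. \textbf{105} (2016), 734--743.

\bibitem[BPS2]{BPS2} M. A. Barja, R. Pardini and L. Stoppino, \emph{Linear systems on irregular varieties}, J. Inst. Math. Jussieu \textbf{19} (2020), 2087--2125.

\bibitem[BO]{BO} F. Bogomolov and B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, in: Birational algebraic geometry, Contemp. Math. \textbf{207}, Amer. Math. Soc., 1997, 25--41.

\bibitem[D]{D} O. Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. \textbf{467} (1995), 187--197.

\bibitem[E]{E} M. Enokizono, \emph{Durfee-type inequality for complete intersection surface singularities}, Duke Math. J. \textbf{170} (2021), 1--21.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

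\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 355--452.

\bibitem[I]{I} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. \textbf{21} (1985), 719--735.

\bibitem[J]{J} Z. Jiang, \emph{On Severi type inequalities}, Math. Ann. \textbf{379} (2021), 133--158.

\bibitem[La]{La} H.~B. Laufer, \emph{Versal deformations for two-dimensional pseudoconvex manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{7} (1980), 511--521.

\bibitem[LZ]{LZ} X. Lu and K. Zuo, \emph{On Severi type inequalities for irregular surfaces}, Int. Math. Res. Not. (2019), 231--248.

\bibitem[Ma]{Ma} M. Manetti, \emph{Surfaces of Albanese general type and the Severi conjecture}, Math. Nachr. \textbf{261/262} (2003), 105--122.

\bibitem[P]{P} R. Pardini, \emph{The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. \textbf{159} (2005), 669--672.

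\end{thebibliography}

\end{document}
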